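\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\usepackage{geometry}

\newcommand{\leqs}{\leqslant }
\newcommand{\geqs}{\geqslant }
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Moments beyond the fourth of additive twists]{Sharp bounds for moments beyond the fourth of additively twisted modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, unconditionally, the order of magnitude of the $2k$th moment of the additive twists $L(\frac12+it,a/q)$ of a modular $L$-function, averaged over $q\leqs Q$ and $|t|\leqs T\leqs Q$, for all real $0\leqs k<5/2$. For the partial sums with a real twist we obtain an asymptotic formula in the same range of $k$, uniformly in the height.
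\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of moments of $L$-functions on the critical line when the exponent exceeds four. Heap, Radziwi{\l\l} and Soundararajan \cite{HRS} proved that
$$
\int_T^{2T}|\zeta(\tfrac12+it)|^{2k}dt\ll T(\log T)^{k^2}\qquad (0\leqs k\leqs 2),
$$
a bound that Harper \cite{Ha} had obtained for every $k$ on the Riemann Hypothesis. Their argument descends from an integral moment that can be evaluated with a twist, and so it stops at the fourth. For $k>2$ even the power of $T$ is unknown; see de Faveri and Pandey \cite{FP} for recent progress. We give a method for sharp bounds which needs no higher moment to descend from, and which passes the fourth moment in a family of degree two. The method requires an average over additive twists, and these have no Euler product. It does not extend the range $k\leqs2$ for $\zeta$ itself.

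Fix a Hecke eigenform $f(z)=\sum_{n\geqs1}\lambda(n)n^{(\kappa-1)/2}e(nz)$, cuspidal of weight $\kappa$ for $SL_2(\ZZ)$, with $\lambda(1)=1$. For $(a,q)=1$ the series
$$
L(z,a/q)=\sum_{n\geqs 1}\lambda(n)e(na/q)n^{-z}
$$
extends to an entire function, with analytic conductor $q^2(1+|t|)^2$ at $z=\frac12+it$. Put
$$
I_k(Q,T)=\sum_{q\leqs Q}\ \sum_{\substack{a \bmod q\\ (a,q)=1}}\int_{-T}^{T}|L(\tfrac12+it,a/q)|^{2k}dt.
$$
The central values are known to obey a Gaussian law, by work of Petridis and Risager \cite{PR} (for forms of weight two), Nordentoft \cite{No}, and Bettin and Drappeau \cite{BeD}. We are interested in heights as large as the denominators, where the large sieve treats $k\leqs1$.

\begin{theorem}\label{thm1}
Let $0\leqs k<5/2$. If $T$ is sufficiently large and $Q\geqs T$, then
$$
I_k(Q,T)\asymp Q^2T(\log Q)^k .
$$
Moreover $I_{5/2}(Q,T)\ll Q^2T^{1+\eps}(\log Q)^{5/2}$.
\end{theorem}

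A customary measure of the difficulty of a moment is the logarithm of the conductor of $|L|^{2k}$ divided by the logarithm of the size of the family. This ratio is $4$ for the fourth moment of $\zeta$ and $6$ for the sixth. For $I_{5/2}(T,T)$ it is $20/3$.

When the twist is a real number we can find the leading constant. By Rankin's theorem, $\sum_{n\leqs X}\lambda(n)^2\sim c_fX$ for some $c_f>0$.

\begin{theorem}\label{thm2}
Let $0\leqs k<5/2$. As $X\to\infty$, uniformly for $T\geqs1$,
$$
\frac1{2T}\int_{-T}^T\int_0^1\Big|\sum_{n\leqs X}\frac{\lambda(n)e(n\alpha)}{n^{1/2+it}}\Big|^{2k}d\alpha\,dt\sim\Gamma(k+1)(c_f\log X)^k .
$$
\end{theorem}

Both theorems rest on an estimate for large values in which nothing is lost in the length or the height. We write $\PP$ and $\EE$ for probability and expectation when $(\alpha,t)$ is uniform in $[0,1]\times[-T,T]$.

\begin{theorem}\label{thm3}
Let $N,T,V\geqs1$, and let $I\subset[N,4N)$ be an interval. Then
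$$
\PP\Big(\Big|\sum_{n\in I}\frac{\lambda(n)e(n\alpha)}{n^{1/2+it}}\Big|>V\Big)\ll_{f,\eps}
\begin{cases}V^{-6+\eps}&\text{if }N\geqs T,\\ V^{-5+\eps}&\text{if }N<T.\end{cases}
$$
\end{theorem}

The exponent $6$ at $N=T$ and the exponent $5$ at $N=T^{2/3}$ each correspond to the Weyl bound $T^{1/3+\eps}$ for an individual sum. Proposition \ref{sixth} below also contains Jutila's estimate \cite{Ju} of $T^{2+\eps}$ for the sixth moment of the untwisted $L$-function.

Our main step is to iterate the decoupling theorem of Bourgain and Demeter \cite{BD} on $SL_2(\ZZ)\backslash SL_2(\RR)$, where a long twisted horocycle integral breaks into shorter integrals of the same kind. This bounds such integrals in $L^6$. The closest earlier results that we know are the $L^4$ bound of Bernstein and Reznikov \cite{BR} for the $K$-types of a fixed automorphic representation, and the pointwise bounds for twisted horocycle integrals of Venkatesh \cite{Ve} and of Flaminio, Forni and Tanis \cite{FFT}. Bourgain \cite{Bo} applied decoupling to $\zeta$ in a different way. To remove the factor $T^\eps$ we decouple only as far as a scale that is a power of $V$, and show that the mean square at that scale is nearly constant. This use of the square function comes from the high-low method of Guth, Maldague and Wang \cite{GMW}.

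\section{Plan of the proofs}\label{plan}

Implied constants may depend on $f$, $k$ and $\eps$. Let $N$ be a power of two, and fix an interval $I_0\subset[N,4N)$. Put $c_n=\lambda(n)/\sqrt n$ for $n\in I_0$, and $c_n=0$ otherwise. The theorems of Rankin and Deligne give $\sum|c_n|^2\ll1$ and $c_n\ll N^{-1/2+\eps}$. For an interval $I$ write
$$
F_I(\alpha,t)=\sum_{n\in I}c_ne(n\alpha+t\log n),\qquad S_I(\alpha)=F_I(\alpha,0),\qquad F=F_{I_0}.
$$
Using $e(t\log n)$ in place of $n^{-it}$ affects our upper bounds only by a constant factor. For a power of two $K$, let $\II_K$ be the partition of $[N,4N)$ into half-open intervals of length $N/K$, and set
$$
M_p(K)=\sum_{I\in\II_K}\int_0^1|S_I(\alpha)|^pd\alpha .
$$
Finally, let
$$
C_d(t)=\sum_nc_{n+d}\overline{c_n}\,e\big(t\log(1+d/n)\big)
$$
be the $d$th Fourier coefficient of $|F(\cdot,t)|^2$. We often use the following consequence of the theorem of M. Riesz and partial summation: for $1<p<\infty$, any interval $I$ and any weight $W$,
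\begin{equation}\label{riesz}
\Big\|\sum_{n\in I}W(n)b_ne(n\alpha)\Big\|_{L^p[0,1]}\ll_p\big(\sup_I|W|+\operatorname{Var}_IW\big)\Big\|\sum_nb_ne(n\alpha)\Big\|_{L^p[0,1]} .
\end{equation}

Theorem \ref{thm3} is a consequence of four propositions, which are proved in Sections \ref{s3}--\ref{s5}. The first two give square root cancellation in $L^6$, up to a small power.

\begin{proposition}\label{short}
We have $M_6(K)\ll K^\eps(K^{-2}+N^{-1})$.
\end{proposition}

\begin{proposition}\label{sixth}
We have $\EE|F|^6\ll T^\eps(1+T/N)$. If $T\geqs N^2$, then $\EE|F|^6\ll T^\eps$.
\end{proposition}

The third says that the mean of $|F|^2$ over an arc of length $s/N$ fluctuates little.

\begin{proposition}\label{variance}
There is a constant $c>0$ such that, for all $s\geqs2$ and $T\geqs1$,
$$
\Delta(s):=\EE\sum_{1\leqs d\leqs N/s}|C_d(t)|^2\ll s^{-c}.
$$
\end{proposition}

The fourth uses only the size of the coefficients.

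\begin{proposition}\label{level}
If $10\leqs s\leqs\sqrt T$, then
\begin{equation}\label{level1}
\PP(|F|>V)\ll s^\eps V^{-6}+\Delta(s).
\end{equation}
If $N\leqs T\leqs N^2$, then
\begin{equation}\label{level2}
\PP(|F|>V)\ll T^\eps\Big(V^{-6}+\frac NTV^{-4}\Big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm3}]
By splitting $I$ we may assume that $N$ is a power of two, provided that the condition in the first case is relaxed to $T\leqs 2N$. Take $s=10V^{6/c}$. If $s\leqs\sqrt T$, then \eqref{level1} and Proposition \ref{variance} give $\PP(|F|>V)\ll V^{-6+\eps}$.

Otherwise $T\ll V^{12/c}$, and factors $T^\eps$ are harmless. If $T\leqs 2N$ or $T\geqs N^2$ we apply Proposition \ref{sixth}. In the remaining range, Proposition \ref{sixth} and \eqref{level2} give
\[
\PP(|F|>V)\ll T^\eps\Big(V^{-6}+\min\Big(\frac TNV^{-6},\frac NTV^{-4}\Big)\Big)\ll T^\eps V^{-5}.\qedhere
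\]
\end{proof}

Let $B(\alpha,t)$ be the sum of $\lambda(n)e(n\alpha)n^{-1/2-it}$ over an interval that meets $\ell$ of the ranges $[2^j,2^{j+1})$. By Theorem \ref{thm3} each dyadic piece is bounded in $L^p$ for $p<5$. The Littlewood--Paley inequality in $\alpha$, followed by Minkowski's inequality, therefore gives
\begin{equation}\label{LP}
\EE|B|^p\ll \ell^{p/2}\qquad(2\leqs p<5).
\end{equation}
For $p=5$ the same holds with an extra factor $T^\eps$, since a piece with $N<T$ is trivially $O(T)$. We deduce Theorems \ref{thm1} and \ref{thm2} from \eqref{LP} in Sections \ref{s6} and \ref{s7}.

\section{Proofs of Propositions \ref{short} and \ref{sixth}}\label{s3}

We use decoupling in the following form (see \cite{BD}, and \cite{BD2} for the local version). Let $\gamma$ be a fixed smooth function on a compact interval, with $\gamma''\ne0$. For a finite complex measure $\mu$ on that interval put $E_\tau(x)=\int_\tau e(x_1\xi+x_2\gamma(\xi))d\mu(\xi)$. If $R=s^2\geqs1$ and $\tau$ runs over a partition into intervals of length $1/s$, then
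\begin{equation}\label{dec}
\int_{|x|\leqs R}\Big|\sum_\tau E_\tau(x)\Big|^6dx\ll s^{2+\eps}\sum_\tau\int_{\RR^2}|E_\tau(x)|^6\Big(1+\frac{|x|}R\Big)^{-100}dx .
\end{equation}
Here we have applied H\"older's inequality to the usual $\ell^2$ sum.

Let $\XX=SL_2(\ZZ)\backslash SL_2(\RR)$, with its invariant probability measure, and write
$$
n_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad \bar n_z=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
$$
Let $\phi$ be the usual lift of $f$ to $\XX$, so that
\begin{equation}\label{fourier}
\phi(n_\alpha a_yn_u)=\sum_{n\geqs1}\frac{\lambda(n)}{\sqrt n}(ny)^{\kappa/2}e^{-2\pi ny}e(n\alpha+nyu).
\end{equation}
As $f$ is cuspidal, $\phi$ and all its derivatives along the Lie algebra are bounded. Define
$$
J(g;H,\xi)=\int_0^H\phi(gn_u)e(-\xi u)du .
$$
A small right translation of $g$ inserts a quadratic phase in this integral.

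\begin{lemma}\label{linear}
Let $1\leqs R\leqs\sqrt K/10$, $0\leqs H\leqs K$, $\frac12\leqs\xi\leqs2$ and $|x|\leqs R$. Put $\rho=1+x_1/(\xi K)$ and $z=-x_2/(\xi K^2)$. Then
$$
J(ga_\rho\bar n_z;H,\xi)=\int_0^H\phi(gn_v)e\Big(-\xi v+x_1\frac vK+x_2\frac{v^2}{K^2}\Big)dv+O(R^2).
$$
\end{lemma}

\begin{proof}
With $D=1+zu$ and $v=\rho u/D$ we have $a_\rho\bar n_zn_u=n_va_{\rho/D^2}\bar n_{z/D}$. For $0\leqs u\leqs K$ the last two factors are within $O(R/K)$ of the identity, so that $\phi(ga_\rho\bar n_zn_u)=\phi(gn_v)+O(R/K)$. Also
$$
u=\frac v{\rho-zv}=v-(\rho-1)v+zv^2+O(R^2/K),\qquad \frac{du}{dv}=1+O(R/K).
$$
Changing the variable to $v$ moves the upper endpoint by $O(R)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L6}
For $K\geqs1$, let $A(K)$ be the supremum of $K^{-1/2}\|J(\cdot\,;H,\xi)\|_{L^6(\XX)}$ over $0\leqs H\leqs K$ and $|\xi-1|\leqs K^{-1/4}$. Then $A(K)\ll K^\eps$.
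\end{lemma}

\begin{proof}
Trivially $A(K)\ll\sqrt K$, so let $K$ be large. Put $s=\lceil K^{1/8}\rceil$, $R=s^2$ and $K_1=K^{7/8}$. Split the integral in Lemma \ref{linear} into parts $E_\tau(x;g)$, according to the interval $\tau\subset[0,1]$ of length $1/s$ that contains $v/K$. Right translation preserves the measure on $\XX$. We may therefore average over $|x|\leqs R$, and apply \eqref{dec} for each $g$, to obtain
\begin{equation}\label{step}
\|J(\cdot\,;H,\xi)\|_6^6\ll K^3+\frac{s^{2+\eps}}{R^2}\sum_\tau\int_{\RR^2}\|E_\tau(x;\cdot)\|_6^6\Big(1+\frac{|x|}R\Big)^{-100}dx .
\end{equation}
The range $|x|>\sqrt K$ contributes $O(1)$, by the trivial bound $E_\tau\ll K$.

Suppose that $|x|\leqs\sqrt K$. In $E_\tau$ write $v=v_0+w$ with $0\leqs w\leqs K/s\leqs K_1$. Up to a constant the phase is $-\xi'w+x_2w^2/K^2$, where
$$
|\xi'-1|\leqs K^{-1/4}+3K^{-1/2}\leqs K_1^{-1/4}.
$$
The quadratic term has variation at most $|x|/R$, and we remove it by integrating by parts. Since $g\mapsto gn_{v_0}$ preserves the measure,
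$$
\|E_\tau(x;\cdot)\|_6\ll(1+|x|/R)K_1^{1/2}A(K_1).
$$
As $sK_1\ll K$, it follows from \eqref{step} that $1+A(K)\leqs C_\eps K^\eps(1+A(K^{7/8}))$. After $O(\log\log K)$ iterations the argument of $A$ is bounded. Hence $A(K)\ll(\log K)^{O_\eps(1)}K^{8\eps}$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
By subdividing the intervals, it is enough to bound $M_6(2K)$ for $K\geqs128$. Put
$$
\Psi(g)=1+|J(g;K,1)|+\frac1K\int_0^K|J(g;H,1)|dH ,
$$
so that $\|\Psi\|_6^6\ll K^{3+\eps}$ by Lemma \ref{L6}. Let $|z|\leqs K^{-2}$. Writing $g=(g\bar n_z)\bar n_{-z}$, applying Lemma \ref{linear} with $R=1$ and integrating by parts, we find that $J(g;K,1)\ll\Psi(g\bar n_z)$.

Consider the matrices $n_\alpha a_{1/x}\bar n_z$ with $0\leqs\alpha<1$, $N\leqs x\leqs4N$ and $|z|\leqs K^{-2}$. In these coordinates Haar measure is a constant multiple of $d\alpha\,dx\,dz$. We claim that they cover each point of $\XX$ at most $O(1+N/K^2)$ times. Indeed their bottom rows $\sqrt x(z,1)$ lie in a rectangle of area $O(N/K^2)$ centered at the origin. Such a rectangle contains $O(1+N/K^2)$ primitive vectors of any unimodular lattice $\ZZ^2g$: either its lattice points are collinear and at most two are primitive, or their number is bounded by a constant times the area. Moreover the bottom row of $\gamma g$ determines $\gamma\in SL_2(\ZZ)$ up to a factor $n_m$ with $m\in\ZZ$, and $m$ is fixed by the condition $0\leqs\alpha<1$. This proves the claim. Averaging over $z$, we conclude that
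\begin{equation}\label{transfer}
\int_N^{4N}\int_0^1|J(n_\alpha a_{1/x};K,1)|^6d\alpha\,dx\ll (K^2+N)K^{3+\eps}.
\end{equation}

Let $m(v)=\int_0^1e(uv)du$. By \eqref{fourier},
$$
J(n_\alpha a_{1/x};K,1)=K\sum_n\frac{\lambda(n)}{\sqrt n}\Big(\frac nx\Big)^{\kappa/2}e^{-2\pi n/x}\,m\Big(K\Big(\frac nx-1\Big)\Big)e(n\alpha).
$$
If $n$ and $x$ lie in the same $I\in\II_{2K}$, then the argument of $m$ lies in $[-\frac12,\frac12]$, where $|m|\geqs2/\pi$. So \eqref{riesz} gives $\|S_I\|_6^6\ll K^{-6}\int_0^1|J(n_\alpha a_{1/x};K,1)|^6d\alpha$ for every $x\in I$. We average over $x\in I$, sum over $I$, and use \eqref{transfer} to get $M_6(2K)\ll K^{-5}N^{-1}(K^2+N)K^{3+\eps}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sixth}]
Let $K$ be the largest power of two not exceeding $\min(\sqrt T,N)$. Apply \eqref{dec} with $\gamma=\log$, $s=K$, $\xi=n/N$ and $x=(N\alpha,t)$, on translates of the disc. Averaging over the translates gives
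$$
\EE|F|^6\ll\frac{K^{2+\eps}}T\sum_{I\in\II_K}\int_\RR\int_0^1|F_I(\alpha,t)|^6d\alpha\,\Big(1+\frac{|t|}T\Big)^{-50}dt .
$$
If $T<N^2$, then on $I$ the function $t\log n$ is linear in $n$ up to a term of variation $O(|t|/T)$. The linear part translates $\alpha$, and \eqref{riesz} removes the rest. If $T\geqs N^2$, then each $I$ contains one integer. In both cases $\EE|F|^6\ll K^{2+\eps}M_6(K)$. We now use Proposition \ref{short} in the first case, and Deligne's bound $M_6(N)\ll N^{-2+\eps}$ in the second.
\end{proof}

\section{Proof of Proposition \ref{variance}}\label{s4}

We may assume that $s\leqs N$, since otherwise the sum is empty. As $M_2(K)\ll1$, Proposition \ref{short} and the Cauchy--Schwarz inequality give
\begin{equation}\label{M4}
M_4(K)\ll K^\eps(K^{-1}+N^{-1/2})\ll K^{-1/3}\qquad(K\leqs N).
\end{equation}
This will handle all but the smallest shifts $d$. For those we need the mixing of the horocycle flow and the equidistribution of long closed horocycles (see \cite{Ra}, \cite{St} and \cite[\S9]{Ve}). There are absolute constants $0<c_0<1$ and $m_0$ such that
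\begin{align}
\int_\XX\Phi(gn_u)\overline{\Phi(g)}dg&=\Big|\int_\XX\Phi\Big|^2+O\big((1+|u|)^{-c_0}\|\Phi\|_*^2\big),\label{mix}\\
\int_0^1\Phi(n_\alpha a_{1/N})d\alpha&=\int_\XX\Phi+O\big(N^{-c_0}\|\Phi\|_*\big),\label{equi}
\end{align}
where $\|\Phi\|_*$ is the largest supremum of a derivative of $\Phi$ of order at most $m_0$.

\begin{lemma}\label{low}
There is a constant $c_1>0$ such that, for every interval $I$ and $2\leqs s\leqs N$,
$$
\sum_{1\leqs d\leqs N/s}\Big|\int_0^1|S_I(\alpha)|^2e(-d\alpha)d\alpha\Big|^2\ll s^{-c_1}.
$$
\end{lemma}

\begin{proof}
We may assume that $I\subset I_0$. Since $\|S_I\|_4\ll1$, we may also assume that $s$ is large. Let $K\leqs s$ be a power of two. Choose a smooth weight $0\leqs W\leqs1$, of bounded variation and with $W^{(j)}\ll_jK^j$, such that $W(n/N)$ vanishes outside $I$ and equals $1$ at the points of $I$ further than $N/K$ from its endpoints. Put $S_W(\alpha)=\sum c_nW(n/N)e(n\alpha)$. By \eqref{riesz} and \eqref{M4}, $\|S_I-S_W\|_4\ll K^{-1/12}$, and so
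\begin{equation}\label{smooth}
\big\||S_I|^2-|S_W|^2\big\|_2^2\ll K^{-1/6}.
\end{equation}

Define a Schwartz function $h$ by $\int h(u)e(u\xi)du=W(\xi)\xi^{(1-\kappa)/2}e^{2\pi\xi}$, and let $\Theta(g)=\int\phi(gn_u)h(u)du$. Then $S_W(\alpha)=\Theta(n_\alpha a_{1/N})$ by \eqref{fourier}. For $1\leqs L\leqs s/2$ put
$$
\Phi_L(g)=\frac1L\int_0^L|\Theta(gn_u)|^2du-\int_\XX|\Theta|^2 .
$$
Conjugation by $n_u$ has polynomial size on the Lie algebra, so $\||\Theta|^2\|_*\ll K^{O(1)}$ and $\|\Phi_L^2\|_*\ll(KL)^{O(1)}$. Applying \eqref{equi} to $\Phi_L^2$, and then \eqref{mix} to $|\Theta|^2$, we obtain
$$
\int_0^1\Phi_L(n_\alpha a_{1/N})^2d\alpha\ll K^{O(1)}\big(L^{-c_0}+L^{O(1)}s^{-c_0}\big).
$$
For $d\ne0$, the $d$th Fourier coefficient of $\Phi_L(n_\alpha a_{1/N})$ is $m(dL/N)$ times that of $|S_W|^2$, and $|m(dL/N)|\geqs2/\pi$ when $|d|\leqs N/s$. Take $L$ to be a small power of $s$, and $K$ to be about a small power of $L$. The lemma now follows from Parseval's identity and \eqref{smooth}.
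\end{proof}

\begin{proof}[Proof of Proposition \ref{variance}]
Put $\eta=c_1/4$. First consider the shifts $d\leqs2Ns^\eta/T$. We have
$$
C_d(t)=\sum_nc_n\overline{c_{n-d}}\,e\Big(t\log\frac n{n-d}\Big),
$$
and the phase has derivative $O(s^\eta/N)$. The partial sum $\sum_{n\leqs v}c_n\overline{c_{n-d}}$ is the $d$th Fourier coefficient of $|S_{[N,v]}|^2$. By partial summation and Lemma \ref{low}, these shifts contribute $O(s^{2\eta-c_1})$ to $\Delta(s)$.

The other shifts lie in ranges $D\leqs d<2D$, where $D$ is a power of two with $Ns^\eta/T\leqs D\leqs N/s$. Let $K_1$ be the largest power of two not exceeding $\min(TD/N,N)$. Split $C_d$ into parts $C_{d,J}$ according to the interval $J\in\II_{K_1}$ containing $n$. Let $w\geqs0$ be a Schwartz function with $w\geqs1$ on $[-1,1]$ and with $\widehat w$ supported in $[-1,1]$. The derivative of $\log(1+d/n)$ has size $D/N^2$. Hence each $C_{d,J}$ is orthogonal, for the weight $w(t/T)$, to all but $O(1)$ of the others. Further, either $J$ contains a single integer, or $t\log(1+d/n)$ has derivative $O(|t|K_1/(TN))$. By partial summation, therefore,
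\begin{equation}\label{orth}
\EE|C_d|^2\ll\int_{[0,1]}\ \sum_{J\in\II_{K_1}}\Big|\sum_{n\in J(\theta)}c_{n+d}\overline{c_n}\Big|^2d\mu(\theta),
\end{equation}
where $J(\theta)$ is the initial segment of $J$ of relative length $\theta$, and $\mu$ is Lebesgue measure together with a unit mass at $1$.

Let $K=\min(K_1,N/D)$. Each $J$ lies in some $I\in\II_K$, and then $n+d$ lies in the interval $I^+$ which has the same left endpoint as $I$ and three times its length. The inner sum in \eqref{orth} is thus the $d$th Fourier coefficient of $S_{I^+}\overline{S_{J(\theta)}}$. So the sum over $d$ of the integrand in \eqref{orth} is at most
$$
\sum_{I\in\II_K}\int_0^1|S_{I^+}|^2\sum_{J\subset I}|S_{J(\theta)}|^2d\alpha\ll\sum_{I\in\II_K}\|S_{I^+}\|_4^4\ll K^{-1/3}.
$$
Here we used the Cauchy--Schwarz inequality, Rubio de Francia's $L^4$ square function inequality for disjoint intervals \cite{RF}, and \eqref{M4}. Since $K\gg\min(TD/N,N/D)$, summing over $D$ gives $O(s^{-\eta/3}+s^{-1/3})$.
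\end{proof}

\section{Proof of Proposition \ref{level}}\label{s5}

Put $x=(N\alpha,t)$ and
$$
u(x)=\sum_nc_ne\Big(x_1\frac nN+x_2\log\frac nN\Big),
$$
so that $|u|=|F|$. Let $s\geqs10$ and $R=s^2$. We begin by decomposing $u$ into wave packets. Fix a smooth real function $\chi$, supported in $(-1,1)$, with $\sum_j\chi(\xi-j)^2=1$. For integers $l$ and $s-1\leqs j\leqs4s+1$, define
\begin{align*}
\psi_{j,l}(x)&=s\int\chi(s\xi-j)e\big((x_1-sl/2)\xi+x_2\log\xi\big)d\xi,\\
b_{j,l}&=\frac12\sum_nc_n\chi\Big(\frac{sn}N-j\Big)e\Big(\frac{sln}{2N}\Big)=\frac1{2s}\int_\RR u(y,x_2)\overline{\psi_{j,l}(y,x_2)}dy .
\end{align*}
The last formula holds for every $x_2$. By Poisson summation, $u_j:=\sum_lb_{j,l}\psi_{j,l}$ is the sum $u$ with $c_n$ replaced by $c_n\chi(sn/N-j)^2$. Thus $u=\sum_ju_j$. Integration by parts gives
\begin{equation}\label{packet}
\psi_{j,l}(x)\ll_A\Big(\frac{1+|x_2|/R}{1+d_{j,l}(x)}\Big)^A,\qquad\text{where }\ d_{j,l}(x)=\frac1s\Big|x_1-\frac{sl}2+\frac{sx_2}j\Big| .
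\end{equation}

In this section $I$ denotes an interval of indices $j$. Put
$$
u_I=\sum_{j\in I}u_j,\qquad\GG_I(x)=\sum_{j\in I}\sum_l\frac{|b_{j,l}|^2}{(1+d_{j,l}(x))^2}.
$$
Let $u^I$ be the part of $u$ with $sn/N$ at distance less than $1$ from $I$. Let $\sigma_I$ be the sum of $|c_n|^2$ over these $n$, and let $C_d^I$ be the corresponding correlation sums. Fix an integrable function $\Omega(y)\geqs(1+|y|)^{-2}$ with $\widehat\Omega$ supported in $[-1,1]$, and set
$$
G_I(x)=\frac1s\int_\RR|u^I(x_1+y,x_2)|^2\Omega(y/s)dy .
$$
Its mean over $\alpha$ is $\overline G_I=\widehat\Omega(0)\sigma_I\ll1$, and by Parseval's identity
\begin{equation}\label{varG}
\int_0^1\big(G_I(N\alpha,t)-\overline G_I\big)^2d\alpha\ll\sum_{1\leqs d\leqs N/s}|C^I_d(t)|^2 .
\end{equation}

\begin{lemma}\label{bessel}
If $|x_2|\leqs2R$, then $\GG_I(x)\ll G_I(x)$.
\end{lemma}

\begin{proof}
For $m\in\ZZ$, consider the pairs $(j,l)$ with $j\in I$ and $sl/2-sx_2/j-x_1\in[sm,s(m+1))$. There are two for each $j$. Let $P(y)=1+((y-x_1)/s-m)^2$. The functions $P(y)\psi_{j,l}(y,x_2)$ have squared $L^2$ norm $O(s)$, and their Fourier transforms are supported in $|s\xi-j|\leqs1$. They are therefore almost orthogonal. Since $u$ may be replaced by $u^I$ in the formula for $b_{j,l}$, these pairs satisfy
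$$
\sum|b_{j,l}|^2\ll\frac1s\int_\RR|u^I(y,x_2)|^2P(y)^{-2}dy .
$$
Multiply by $(1+|m|)^{-2}$ and sum over $m$.
\end{proof}

Write $\langle h\rangle$ for the upper limit, as $L\to\infty$, of the mean of $h\geqs0$ on $[-L,L]\times[-R,R]$. We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}, which in our notation reads as follows. Let $\delta>0$ be small in terms of $\eps$, and attach to $(j,l)$ the tube $\{|x_2|\leqs R,\ d_{j,l}(x)\leqs R^\delta\}$. Let $\mathbb W$ be a set of pairs with $|b_{j,l}|\asymp b$ whose tubes lie in a disc of radius $O(R)$. If $Y$ is a union of $s\times s$ squares in $|x_2|\leqs R$, each meeting at most $M$ of these tubes, where $M\geqs1$, then
\begin{equation}\label{refined}
\int_Y\Big|\sum_{\mathbb W}b_{j,l}\psi_{j,l}\Big|^6\ll R^\eps M^2b^6sR\,|\mathbb W| .
\end{equation}

\begin{lemma}\label{flat}
For fixed $r\geqs1$ we have $\langle|u_I|^6\mathbf 1_{\GG_I\leqs r}\rangle\ll_rR^\eps\sigma_I+R^{-10}$.
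\end{lemma}

\begin{proof}
Let $Y_0$ be the part of the rectangle $[v,v+R]\times[-R,R]$ on which $\GG_I\leqs r$. For $x\in Y_0$ and $j\in I$ we have $b_{j,l}\ll1+d_{j,l}(x)$. By \eqref{packet}, the pairs whose tubes miss $Y_0$, and those with $|b_{j,l}|<R^{-10}$, contribute $O(R^{-5})$ to $u_I(x)$. The remaining pairs fall into $O(\log R)$ classes $\mathbb W$ on which $|b_{j,l}|\asymp b\ll R^\delta$. By the definition of $\GG_I$, an $s\times s$ square that meets $Y_0$ meets $O(R^{2\delta}b^{-2})$ tubes of such a class. So \eqref{refined} bounds the contribution of the class by
$$
\ll R^{\eps+4\delta}b^2sR\,|\mathbb W|\ll R^{\eps+4\delta}\int_{v-5R}^{v+6R}\int_{-R}^R\GG_I(x)\,dx_2\,dx_1 .
$$
Now sum over $v\in R\ZZ$ and apply Lemma \ref{bessel}.
\end{proof}

\begin{proof}[Proof of \eqref{level1}]
Let $I$ be the set of all indices. By \eqref{varG}, the probability that $G_I>\overline G_I+1$ is $O(\Delta(s))$. By Lemmas \ref{bessel} and \ref{flat}, the set on which $G_I\leqs\overline G_I+1$ and $|u|>V$ has density $O(s^\eps V^{-6})$ in the strip $|x_2|\leqs R$. The same holds in any translate of this strip, since a translation only changes the arguments of the $c_n$. As $R\leqs T$, we may cover $|t|\leqs T$ by $O(T/R)$ such strips.
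\end{proof}

For the parabola, estimates like \eqref{level2} are due to Fu, Guth and Maldague \cite{FGM}. We give a proof for our curve, using the broad-narrow decomposition of Bourgain and Guth \cite{BG}.

\begin{proof}[Proof of \eqref{level2}]
We may assume that $T$ is large. Take $s=\sqrt T\leqs N$, so that $R=T$, and let $A=\lceil T^\eps\rceil$. Consider the intervals of indices $[A^mi,A^m(i+1))$ of length at most $4As$. If $m\geqs2$, such an interval $I$ has $A$ children $J$. Comparing each $|u_J|$ with the largest of them, we see that
$$
|u_I|\leqs3\max_J|u_J|+A\max_{J,J'\text{ separated}}|u_Ju_{J'}|^{1/2},
$$
where separated means neither equal nor adjacent. We iterate this $O(1/\eps)$ times. It follows that, when $|u|>V$, either $|u_j|\gg V/A$ for some $j$, or $|u_Ju_{J'}|^{1/2}\gg V/A$ for two separated children of some $I$.

Trivially $|u_j|^2\ll T^\eps N/s^2$, and $\sum_j\langle|u_j|^2\rangle\ll1$. So the first event has probability $\ll A^5V^{-4}N/T$.

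Let $r$ be a large constant. If the second event occurs with $\GG_I\leqs r$, then some child $J$ has $|u_J|\gg V/A$ and $\GG_J\leqs r$. There are $O(s)$ intervals $J$ in all, and $\sum_J\sigma_J\ll1$. By Lemma \ref{flat} this has probability $\ll A^7V^{-6}$. It remains to show that
\begin{equation}\label{high}
\sum_I\sum_{J,J'}\big\langle|u_Ju_{J'}|^2\mathbf 1_{\GG_I>r}\big\rangle\ll A^{O(1)}N/T .
\end{equation}

Let $I$ have length $\beta s$, and let $\xi_I=j/s$ for one of its indices $j$. Tile the plane by translates $P$ of the parallelogram $\{|x_1+x_2/\xi_I|\leqs s,\ |x_2|\leqs s/\beta\}$. Those that meet $|x_2|\leqs R$ lie in $|x_2|\leqs2R$. Fix one of them, and choose a Schwartz function $w_P$ adapted to it, with $|w_P|\geqs1$ on $P$ and with Fourier support in the dual parallelogram.

We claim that the Fourier supports of the functions $u_ju_{j'}w_P$, for $j\in J$ and $j'\in J'$, overlap $A^{O(1)}$ times. Put $\gamma_I(\xi)=\log\xi-\xi/\xi_I$. A point of the support determines $\xi+\xi'$ to within $O(1/s)$, and $\gamma_I(\xi)+\gamma_I(\xi')$ to within $O(\beta/s)$, where $\xi,\xi'$ are frequencies of $u_j,u_{j'}$. In the ranges concerned $\gamma_I'\ll\beta$, while $\gamma_I'(\xi)-\gamma_I'(\xi')$ has constant sign and size $\gg\beta/A$. Hence $\xi$ and $\xi'$ are determined to within $O(A/s)$, as claimed.

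By \eqref{packet} and the Cauchy--Schwarz inequality, $\sum_{j\in I}|u_j(x)|^2\ll(1+|x_2|/R)^4\GG_I(x)$. Also, for $L\geqs1$, each $d_{j,l}$ with $j\in I$ varies by $O(L)$ on the $L$-fold dilate of $P$, so that $\GG_I$ varies there by a factor $O(L^2)$. Therefore
$$
\int_P|u_Ju_{J'}|^2\ll A^{O(1)}\int_{\RR^2}\Big(\sum_{j\in I}|u_j|^2\Big)^2|w_P|^2\ll A^{O(1)}\int_P\GG_I^2 .
$$
If $\GG_I>r$ somewhere on $P$, and $r$ is large enough, then Lemma \ref{bessel} shows that $G_I\geqs2\overline G_I$ throughout $P$, and so $\GG_I\ll G_I-\overline G_I$ there. By \eqref{varG}, the left side of \eqref{high} is thus
$$
\ll\frac{A^{O(1)}}T\sum_I\sum_{1\leqs d\leqs N/s}\int_{-2T}^{2T}|C_d^I(t)|^2dt .
$$
The frequencies $\log(1+d/n)$ are spaced $\gg d/N^2$ apart, and $\sum_n|c_{n+d}c_n|^2\ll T^\eps/N$. By the mean value theorem for exponential sums, the last expression is
$$
\ll\frac{A^{O(1)}}N\sum_{1\leqs d\leqs N/s}\Big(1+\frac{N^2}{Td}\Big)\ll A^{O(1)}\Big(\frac1{\sqrt T}+\frac NT\Big).
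$$
Since $\sqrt T\leqs N$, this proves \eqref{high}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s6}

Write $D_x(\alpha,t)=\sum_{n\leqs x}\lambda(n)e(n\alpha)n^{-1/2-it}$. We first show that
\begin{equation}\label{upper}
I_k(Q,T)\ll(Q^2+QT)\,T(\log 2QT)^k\qquad(1\leqs k<5/2)
\end{equation}
for all $Q,T\geqs1$. The function $\Lambda(z,a/q)=(q/2\pi)^z\Gamma(z+\frac{\kappa-1}2)L(z,a/q)$ satisfies $\Lambda(z,a/q)=i^\kappa\Lambda(1-z,-\bar a/q)$, where $a\bar a\equiv1\pmod q$. By the usual contour shift, $L(\frac12+it,a/q)$ is equal to
\begin{equation}\label{afe}
\sum_n\frac{\lambda(n)e(na/q)}{n^{1/2+it}}W_t\Big(\frac{2\pi n}q\Big),\qquad W_t(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac\kappa2+it+z)}{\Gamma(\frac\kappa2+it)}y^{-z}e^{z^2}\frac{dz}z,
\end{equation}
plus a unimodular multiple of the same sum with $(a,t)$ replaced by $(-\bar a,-t)$. By symmetry it suffices to treat \eqref{afe}, and we do so in dyadic ranges $q\asymp Q_0$, $1+|t|\asymp T_0$. Put $X=Q_0T_0$. Differentiating $W_t$, using Stirling's formula on the lines $\operatorname{Re}z=\pm1$, and summing by parts, we find that \eqref{afe} is
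$$
\ll\int_1^\infty|D_x(a/q,t)|\min\Big(\frac xX,\frac Xx\Big)\frac{dx}x .
$$
The fractions $a/q$ are spaced $\gg Q_0^{-2}$ apart. Hence the inequalities of Sobolev--Gallagher and Bernstein give
$$
\sum_{q\asymp Q_0}\sum_{(a,q)=1}|D_x(a/q,t)|^{2k}\ll(Q_0^2+x)\int_0^1|D_x(\alpha,t)|^{2k}d\alpha .
$$
By \eqref{LP} and Minkowski's inequality, our dyadic ranges contribute $\ll(Q_0^2+X)T_0(\log2X)^k$. Summing over them proves \eqref{upper}. For $k=5/2$ the same argument loses $T^\eps$, and for $k<1$ we use H\"older's inequality. This gives all the upper bounds in the theorem.

By H\"older's inequality and the upper bound for $k=2$, it suffices to prove the lower bound for $k=1$. Let $1\leqs H\leqs Q$. Moving the contour to the region of absolute convergence, we have
$$
\int_\RR L(\tfrac12+it,a/q)m^{it}e^{-t^2/H^2}dt=\sqrt\pi H\sum_n\frac{\lambda(n)e(na/q)}{\sqrt n}\exp\Big(-\frac{H^2}4\log^2\frac nm\Big).
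$$
For $h\ne0$, the sum of $e(ha/q)$ over the reduced fractions with $q\leqs Q$ is a sum of Ramanujan sums, and is $O(Q|h|^\eps)$. Take $x=Q^{1/4}$. When we sum $L\overline{D_x}$ or $|D_x|^2$ over these fractions, and integrate against $e^{-t^2/H^2}$, the terms $n\ne m$ therefore contribute $O(HQx^2)$. The diagonal terms contribute $\asymp HQ^2\log Q$. By the Cauchy--Schwarz inequality,
$$
\sum_{q\leqs Q}\sum_{(a,q)=1}\int_\RR|L(\tfrac12+it,a/q)|^2e^{-t^2/H^2}dt\gg HQ^2\log Q .
$$
Choose $H=T/C$ with $C$ a large constant. By \eqref{upper}, the range $|t|>T$ contributes $O(e^{-C^2}TQ^2\log Q)$, which is less than half of this lower bound. Thus $I_1(Q,T)\gg Q^2T\log Q$, and the proof is complete.

\section{Proof of Theorem \ref{thm2}}\label{s7}

Let $X\to\infty$, with $T\geqs1$ varying arbitrarily, and put $\mathcal L=\log X$. By \eqref{LP}, the $2k$th powers of $|D_X|/\sqrt{\mathcal L}$ are uniformly integrable. So it suffices to show that $D_X/\sqrt{c_f\mathcal L}$ converges in law to a standard complex Gaussian, whose $2k$th absolute moment is $\Gamma(k+1)$.

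Let $m=\lfloor\mathcal L^{1/4}\rfloor$ and $\ell=m^2$. For $j\geqs0$ with $2^{(j+1)\ell}\leqs X$, let $B_j$ be the part of $D_X$ with $2^{j\ell+2m}\leqs n<2^{(j+1)\ell}$. The omitted terms have mean square $o(\mathcal L)$, so that $\sum_j\EE|B_j|^2\sim c_f\mathcal L$. By \eqref{LP},
\begin{equation}\label{lyap}
\sum_j\EE|B_j|^4\ll\ell\mathcal L=o(\mathcal L^2).
\end{equation}

We claim that, in mean square,
\begin{equation}\label{LLN}
\frac1{\mathcal L}\sum_jB_j^2\to0\qquad\text{and}\qquad\frac1{\mathcal L}\sum_j|B_j|^2\to c_f .
\end{equation}
The $B_j^2$ have disjoint spectra in $\alpha$, and so the first assertion follows from \eqref{lyap}. For the second, split $|B_j|^2$ according to the frequency $d$ in $\alpha$. The terms $d=0$ give the limit. The parts with $|d|>2^{j\ell+m}$ again have disjoint spectra, and are negligible by \eqref{lyap}.

If $0<|d|\leqs2^{j\ell+m}$, then only pairs of integers from equal or adjacent dyadic ranges occur. The $d$th Fourier coefficient of $|B_j|^2$ is therefore that of
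$$
\sum_N\big(|B_{j,[N,4N)}|^2-|B_{j,[2N,4N)}|^2\big),
$$
where $N$ runs over the powers of two in the range of $B_j$, and the subscript restricts the summation. Since $|d|\leqs N/2^m$, Proposition \ref{variance} shows that these frequencies contribute $O(2^{-cm/2})$ in $L^2$ norm for each $N$. Their total is $O(\mathcal L2^{-cm/2})$, and \eqref{LLN} follows.

Finally we replace the $B_j$ by martingale differences. Let $\mathcal F_j$ be generated by $t$ and the first $j\ell+m$ binary digits of $\alpha$, and put $B_j'=\EE(B_j|\mathcal F_{j+1})-\EE(B_j|\mathcal F_j)$. Poincar\'e's inequality gives $\|B_j-\EE(B_j|\mathcal F_{j+1})\|_2\ll2^{-m}\|B_j\|_2$. Let $\delta=2^{-j\ell-m}$, and let $P$ be the primitive of $B_j$ in $\alpha$ with mean zero, so that $\|P\|_2\leqs2^{-m}\delta\|B_j\|_2$. The values of $\EE(B_j|\mathcal F_j)$ are difference quotients of $P$, and hence by the Sobolev--Gallagher inequality
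$$
\|\EE(B_j|\mathcal F_j)\|_2^2\ll\delta^{-2}\big(\|P\|_2^2+\delta\|P\|_2\|B_j\|_2\big)\ll2^{-m}\|B_j\|_2^2 .
$$
Thus $\sum_j\|B_j-B_j'\|_2=o(1)$.

For fixed $z\in\mathbb C$, consider the martingale differences $Y_j=\operatorname{Re}(zB_j')/\sqrt{c_f\mathcal L}$. By \eqref{lyap}, $\max_j|Y_j|\to0$ in $L^2$, and by \eqref{LLN}, $\sum_jY_j^2\to|z|^2/2$ in probability. Under these two conditions McLeish's theorem \cite{Mc} shows that $\sum_jY_j$ is asymptotically normal, with mean $0$ and variance $|z|^2/2$. As $z$ is arbitrary, Theorem \ref{thm2} follows.

\end{document}
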